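\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\title{Minimum-Delay Space-Time Codes Beyond the Hurwitz--Radon Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a multiple-input single-output (MISO) channel, the distance that a space-time code guarantees for every channel direction is the least singular value of its codeword differences. For $n\times n$ codes, the resulting worst-channel coding gain is $O(n)$. For orthogonal designs, and for all lattices that never collapse at the receiver, a topological obstruction reduces it to $O(\log n)$. For number field and quaternionic multi-block codes it is bounded. We prove that the optimal gain is $n^{1-o(1)}$. More precisely, for every $\varepsilon>0$ and all large $n$ there are $2^{n^{1-\varepsilon}}$ real symmetric $n\times n$ matrices of norm at most one whose pairwise differences have no singular value below $n^{-\varepsilon}$. Spaces of invertible matrices yield only $2^{O(\log^2 n)}$ such matrices. The construction is nonlinear: the difference of two codewords carries out a reversible computation that decides which of the two messages is larger. Consequences are given for codes of fixed data rate, unitary codes, and packings of half-dimensional subspaces.
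\end{abstract}

\section{Introduction and background}
\label{intro}

With the Alamouti code \cite{Alam}, the receiver sees a scaled isometric copy of the signal constellation, whatever the nonzero channel vector is. Much of the early work on space-time codes was an attempt to retain this property with more than two transmit antennas. By the Hurwitz--Radon theory, however, a square orthogonal design for $n$ antennas carries at most $2\log_2 n+2$ real symbols \cite{TJC}, \cite{TH}. Adams, Lax and Phillips \cite{ALP} showed that the same bound holds as soon as all nonzero matrices of the design are invertible. The obstruction is thus topological, and a linear design cannot avoid it by being only approximately orthogonal.

Lattices from division algebras have much higher rank, but their real spans contain singular matrices. Hollanti, Lahtonen and Lu \cite{HLL} pursued two aims for such MISO lattices. One was density: using ideals and a maximal order, they brought the packing gains of $D_8$ and $E_8$ to four antennas. The other was low \emph{sensitivity}, meaning that few channel vectors should make the received lattice collapse. Their quaternionic lattices collapse less often than number field lattices, and their tradeoff analysis rests on a lower bound for the least singular value of a codeword. That singular value is the universal design criterion for MISO channels \cite{KW}, \cite{TV}. It is natural to ask how far the two aims are compatible: how much packing gain can a minimum-delay code keep on \emph{every} channel?

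We answer this question up to a factor $n^{o(1)}$. Our contributions are the following.
\begin{itemize}
\item The best worst-channel coding gain of an $n\times n$ code is $n^{1-o(1)}$. It has the same growth exponent as the gain of the best sphere packings in $\C^n$, and the Hurwitz--Radon bound does not govern finite codes.
\item At every fixed data rate there are $n\times n$ codes with worst-channel distance $\exp(-n^{o(1)})$.
\item The same construction gives large unitary codes, and $2^{n^{1-o(1)}}$ subspaces of dimension $n$ in $\R^{2n}$ with all principal angles at least $n^{-o(1)}$.
\end{itemize}

Let us fix the setting. A code is a finite set $\CC\subset\C^{n\times n}$ with at least two elements, and its data rate is $n^{-1}\log_2|\CC|$. The receiver knows the channel $\mathbf h\in\C^n$ and observes $\mathbf hX$, $X\in\CC$, in Gaussian noise. We write $\|X\|$ for the operator norm, $\|X\|_F$ for the Frobenius norm and $\smin(X)$ for the least singular value. Put
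$$
d(\CC)=\min_{X\ne X'}\smin(X-X'),\qquad P(\CC)=\frac1{n|\CC|}\sum_{X\in\CC}\|X\|_F^2 .
$$
Then $d(\CC)$ is the minimum distance of $\mathbf h\CC$ for the worst unit vector $\mathbf h$, and $P(\CC)$ is the mean received energy per codeword for a uniformly distributed unit vector $\mathbf h$. The \emph{worst-channel coding gain} is the usual ratio of squared distance to four times the energy per bit,
$$
\Gamma(\CC)=\frac{d(\CC)^2\log_2|\CC|}{4P(\CC)} .
$$
It equals one for the Alamouti code with QPSK symbols. Let $\Gamma_n$ be its supremum over all $n\times n$ codes.

\begin{thm}
\label{main}
For every $\varepsilon>0$ and every sufficiently large $n$ there is a set $\CC$ of real symmetric $n\times n$ matrices of norm at most one with
$$
|\CC|\ge 2^{n^{1-\varepsilon}}\qquad\text{and}\qquad d(\CC)\ge n^{-\varepsilon}.
$$
Moreover, $n^{1-o(1)}\le\Gamma_n\le 4n+1$.
\end{thm}

The theorem includes odd $n$, where no two-dimensional space of real $n\times n$ matrices has all its nonzero elements invertible. The difficulty is specific to minimum delay. For $n\times 2n$ matrices, independent Gaussian codewords already have a gain of order $n$, whereas a square Gaussian matrix of norm about one typically has a singular value of order $1/n$.

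We know of no earlier family of square codes whose gain grows faster than $\log n$. Full-rate codes from cyclic division algebras \cite{EKPKL} are approximately universal \cite{TV}, and approximately universal lattices of smaller rank are studied in \cite{EJ}. These results concern high rates with $n$ fixed, and they do not control the dependence on $n$. In geometric terms our problem is Grassmannian packing in the spectral distance \cite{DHST}. For half-dimensional subspaces, the extremal equi-isoclinic configurations are again limited by Hurwitz--Radon numbers \cite{LS}, \cite{FGI}.

The topological obstruction uses the fact that, in a linear design, a difference $X-X'$ can be deformed continuously into $X'-X$. A finite code can break this symmetry by ordering its messages. We arrange that the pseudoinverse of a codeword difference has a large, almost definite part whose sign tells which message is larger. This part is then used to remove the kernel of the difference.

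Section \ref{upper} contains the upper bounds. Section \ref{programs} constructs a reversible program that compares two messages, and Section \ref{matrices} converts it into symmetric matrices. Their differences are made invertible in Section \ref{border}. Theorem \ref{main} and its consequences are proved in Section \ref{gain}.

\section{Upper bounds and collapsing lattices}
\label{upper}

In the terminology of \cite{HLL}, a matrix lattice collapses at $\mathbf h$ when $X\mapsto\mathbf hX$ is not injective on its real span. It therefore collapses at no $\mathbf h\neq0$ exactly when all nonzero matrices in that span are invertible.

\begin{lemma}
\label{packing}
If $N\ge2$ points of $\R^a$ have pairwise distances at least $d>0$ and mean squared norm at most $P$, then $d^2\log_2N/(4P)\le 2a+1$.
\end{lemma}

\begin{IEEEproof}
The mean squared distance of two independently chosen points lies between $d^2/2$ and $2P$. Hence $u=2\sqrt P/d\ge1$. At least half of the points have norm at most $\sqrt{2P}$, so comparing volumes gives $N/2\le(1+\sqrt2u)^a\le4^{au}$. Thus $\log_2N\le(2a+1)u^2$.
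\end{IEEEproof}

\begin{proposition}
\label{barrier}
Let $\CC$ be an $n\times n$ code.
\begin{enumerate}
\item Always $\Gamma(\CC)\le4n+1$.
\item If all nonzero matrices in the real span of $\CC$ are invertible, then $\Gamma(\CC)\le4\log_2n+5$.
\item If there are unitary $U,U'$ such that the matrices $UXU'$, $X\in\CC$, have a common block diagonal form with square blocks of size at most $a$, then $\Gamma(\CC)\le4a+1$.
\end{enumerate}
\end{proposition}

\begin{IEEEproof}
Some row of the codewords has mean squared norm at most $P(\CC)$, and its values are at distance at least $d(\CC)$ from each other. Apply Lemma \ref{packing} to this row. In general it lies in a real space of dimension $2n$. In the third case, after replacing $X$ by $UXU'$, it lies in one of dimension $2a$. In the second case we use the theorem of \cite{ALP}: if $2^b$ is the largest power of two dividing $n$, a real space of complex $n\times n$ matrices whose nonzero elements are invertible has dimension at most $2b+2$.
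\end{IEEEproof}

\begin{remark}
\label{sizes}
The third case covers number field codes ($a=1$) and the quaternionic lattices of \cite{HLL}, together with their multi-block extensions to more antennas ($a=2$). If the codewords have norm at most one and a row lies in $\R^a$, comparing volumes also gives $|\CC|\le(1+2/d(\CC))^a$. At distance $n^{-\varepsilon}$ this permits $2^{O(n\log n)}$ codewords in general, $2^{O(\log^2n)}$ in the second case, and polynomially many for bounded blocks.
\end{remark}

\section{Reversible programs and the comparison of messages}
\label{programs}

Messages are strings in $\{0,1\}^L$. For $x\ne y$, put $\sgn(x,y)=1$ if $x$ has a one at the first position where they differ, and $\sgn(x,y)=-1$ otherwise.

\begin{definition}
A \emph{program} of even length $T\geq 2$ on a finite set $S$ is a family of permutations $\pi^t_x$ of $S$, where $1\le t\le T$ and $x\in\{0,1\}^L$, with $\pi^1_x$ the identity. Its \emph{run} on the ordered pair $(x,y)$ is
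$$
\Pi_{x,y}=\pi^T_y\,\pi^{T-1}_x\cdots\pi^2_y\,\pi^1_x .
$$
\end{definition}

The size of our matrices will be roughly $|S|$ times a power of $T$. We therefore need a short program with little more than $L$ states. It must also work from a constant fraction of all states, so it cannot store the position of the first difference.

\begin{proposition}
\label{compare}
For every integer $k\ge1$ there are integers $B\ge2$, $M$ and $C$ with the following property. For each $L=B^\ell$ there are a program on a set $S$, a subset $S_0\subset S$ and a map $o:S\to\{\pm1\}$ such that
$$
L\le|S_0|\le CL^{1+1/k},\qquad T\le CL^{1/k},
$$
and
\begin{itemize}
\item[(P1)] $|S|=M|S_0|$;
\item[(P2)] for fixed $t$ and $s$, each of $\pi^t_x(s)$ and $(\pi^t_x)^{-1}(s)$ takes at most $M$ values as $x$ varies;
\item[(P3)] whenever $x\ne y$, we have $o(\Pi_{x,y}(s))=\sgn(x,y)$ for at least $99\%$ of the states $s\in S_0$.
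\end{itemize}
\end{proposition}

The proof combines several known techniques. Computing in memory with arbitrary initial content, which must be restored afterwards, is catalytic computation \cite{BCKLS}; a related communication model appears in \cite{KL}. Lemma \ref{rules}(b) adapts ideas of Potechin \cite{Pot} and of Cook and Mertz \cite{CM20}. Reading a table entry from a polynomial along a line goes back to Beaver and Feigenbaum \cite{BF}, and was used catalytically in \cite{CM24}. Locating a first difference by hashing is familiar from communication complexity \cite{Nis}, and error reduction by expanders is standard \cite{HLW}.

\subsection{Rules for register computations}

Fix a power of two $m\ge10k$, and set
$$
q=m^{k+1},\qquad B=m^{km},\qquad \eta=\frac1{8q(m+1)},\qquad r=\frac{16}{\eta}.
$$
Let $F=\F_q$, $\Sigma=\F_{q^{m-1}}$, $G_0=\Sigma^B$ and $G=G_0^r$. These are $F$-vector spaces in characteristic two. We regard $F\subset\Sigma\subset G_0\subset G$, using first coordinates for the last two inclusions. Since $m\ge16$ and $q^2\le m^{4k}$, we have
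\begin{equation}
\label{param}
B/|\Sigma|=qm^{-m}\le\eta,\qquad 272\,rmq\le m^{4k+6}\le m^m=B^{1/k}.
\end{equation}

Consider two parties, each holding an input. They act on states
$$
(\rho,u,v,z)\in\Omega\times G\times G\times G^G,
$$
where $\Omega$ is a finite set and $z$ is a function from $G$ to $G$. A \emph{public step} is any permutation of the states that is independent of the inputs. A \emph{private step} belongs to one party, and adds to $u$ an element of $G$ determined by $\rho$ and that party's input.

Let $f:\Omega\to G$ be a function that may depend on both inputs. We write $\cost(f)\le c$ if there is a fixed sequence of steps, at most $c$ of them private, whose net effect for all inputs and all states is
$$
(\rho,u,v,z)\mapsto(\rho,u+f(\rho),v,z).
$$

\begin{lemma}
\label{rules}
The following rules hold.
\begin{itemize}
\item[(a)] $\cost(f+f')\le\cost(f)+\cost(f')$.
\item[(b)] $\cost(\Phi\circ f)\le4\cost(f)$ for every fixed map $\Phi:G\to G$.
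\item[(c)] $\cost(f\circ\psi)\le\cost(f)$ for every fixed permutation $\psi$ of $\Omega$.
\item[(d)] Let $\Omega=F\times\Omega'$, and let $p:\Omega\to F$ be independent of the first coordinate. If $\varphi$ is the permutation of $\Omega$ that adds $p$ to the first coordinate, then $\cost(f\circ\varphi)\le\cost(f)+4\cost(p)$.
\item[(e)] Let $f[\alpha;\beta]$ have cost at most $c$ for inputs $\alpha,\beta$. Adjoin a coordinate $\tau$ to $\Omega$, and let the parties derive $\alpha_\tau$ and $\beta_\tau$ from $\tau$ and their respective inputs. Then $(\tau,\rho)\mapsto f[\alpha_\tau;\beta_\tau](\rho)$ has cost at most $c$.
\end{itemize}
\end{lemma}

\begin{IEEEproof}
Let $\mathsf R_f$ denote a sequence of steps for $f$. For (a), concatenate the sequences. For (c), apply $\psi$, then $\mathsf R_f$, then $\psi^{-1}$. For (e), use the given sequence for each value of $\tau$, which no step changes.

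For (b), let $\mathsf A$ be the public step that adds $z(u)$ to $v$. Let $\mathsf B$ be the public step that adds the function $a\mapsto\Phi(u+a)$ to $z$. Starting from $(\rho,u_0,v_0,z_0)$, perform
$$
\mathsf A,\ \mathsf R_f,\ \mathsf B,\ \mathsf R_f,\ \mathsf A,\ \mathsf R_f,\ \mathsf B,\ \mathsf R_f .
$$
The first $\mathsf A$ adds $z_0(u_0)$ to $v$, and the second adds $z_0(u_0)+\Phi(f(\rho))$. The two steps $\mathsf B$ cancel. The net effect is to add $\Phi(f(\rho))$ to $v$. Exchanging $u$ and $v$ before and after gives (b).

For (d), choose an $F$-linear projection $\lambda:G\to F$. Add $\lambda(u)$ to the first coordinate of $\rho$ and apply $\mathsf R_p$, and then do both once more. As $p$ does not depend on that coordinate, the net effect is to apply $\varphi$ to $\rho$. Since $\varphi$ is an involution, performing $\varphi$, $\mathsf R_f$, $\varphi$ proves (d).
\end{IEEEproof}

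\subsection{Retrieving data at the first difference}

Put $\Omega_\ell=(F^m)^\ell$. In the next lemma the first party holds $x\in\Sigma^{B^\ell}$ and $a\in G_0^{B^\ell}$, and the second holds $y\in\Sigma^{B^\ell}$ and $b\in G_0^{B^\ell}$.

\begin{lemma}
\label{retrieve}
For every $\ell\ge0$ there is a function $f_\ell[x,a;y,b]:\Omega_\ell\to G_0$ of cost at most $2B^{\ell/k}$ with the following property. If $x\ne y$ and $i$ is the first position where they differ, then $f_\ell=a_i+b_i$ outside a fraction $\eta$ of $\Omega_\ell$.
\end{lemma}

\begin{IEEEproof}
For $\ell=0$ take $f_0=a+b$. Suppose that $f_{\ell-1}$ has been constructed with cost at most $c$. Cut all four strings into consecutive blocks of length $B$. For the rest of the proof, $x_i=(x_{i,1},\dots,x_{i,B})$ denotes the $i$th block of $x$, and similarly for the other strings. Note that $x_i,y_i\in G_0$. When $x\ne y$, let $(i^*,\beta^*)$ be the block and the position within it of the first difference.

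\emph{Interpolation.} Choose $F_0\subset F$ with $m^k$ elements, and enumerate $F_0^m$ as $\omega(1),\dots,\omega(B)$. For $\alpha\in G_0^B$, let $\widehat\alpha$ be the polynomial in $m$ variables, with coefficients in $G_0$ and degree less than $m^k$ in each variable, that satisfies $\widehat\alpha(\omega(\beta))=\alpha_\beta$. Its total degree is at most $q-m<q-1$. A univariate polynomial of degree less than $q-1$ sums to zero over $F$. Hence
\begin{equation}
\label{line}
\sum_{t\in F\setminus\{0\}}\widehat\alpha(t\tau+\omega(\beta))=\alpha_\beta\qquad\text{for all }\tau\in F^m .
\end{equation}

\emph{Hashing.} For $\sigma\in\Sigma$ define $x^\sigma\in\Sigma^{B^{\ell-1}}$ by $x_i^\sigma=\sum_\beta x_{i,\beta}\sigma^{\beta-1}$. The first difference of $x^\sigma$ and $y^\sigma$ is at $i^*$, unless $\sigma$ is a root of a certain nonzero polynomial of degree less than $B$. By (\ref{param}), this excludes at most a fraction $\eta$ of $\Sigma$.

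Identify $F^{m-1}$ with $\Sigma$, and let $\sigma_j(\tau)$ be $\tau\in F^m$ with its $j$th coordinate deleted. On $\Omega_\ell=F^m\times\Omega_{\ell-1}$ define
\begin{align*}
g_j(\tau,\rho)&=f_{\ell-1}\bigl[x^{\sigma_j(\tau)},(x_i)_i;\ y^{\sigma_j(\tau)},(y_i)_i\bigr](\rho),\qquad 1\le j\le m,\\
g_0(\tau,\rho)&=f_{\ell-1}\bigl[x^{\sigma_1(\tau)},(\widehat{a_i}(\tau))_i;\ y^{\sigma_1(\tau)},(\widehat{b_i}(\tau))_i\bigr](\rho).
\end{align*}
Each has cost at most $c$ by rule (e). For $j\ge1$, call $g_j$ correct at a point if its value there is $x_{i^*}+y_{i^*}$. Call $g_0$ correct if its value is $\widehat{a_{i^*}}(\tau)+\widehat{b_{i^*}}(\tau)$. By induction, each of these functions is correct outside a fraction $2\eta$ of $\Omega_\ell$.

\emph{Shifting the address.} Let $\Phi_j:G\to F$ send a nonzero element of $G_0=\Sigma^B$, with first nonzero coordinate $\beta$, to the $j$th coordinate of $\omega(\beta)$. Let it send all other elements to zero. The function $p_j=\Phi_j\circ g_j$ has cost at most $4c$ and does not depend on $\tau_j$. Let $\varphi_j$ add $p_j$ to $\tau_j$, and put
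$$
f'(\tau,\rho)=\sum_{t\in F\setminus\{0\}}(g_0\circ\varphi_m\circ\dots\circ\varphi_1)(t\tau,\rho).
$$
Rules (a), (c) and (d) give $\cost(f')\le(q-1)(16m+1)c\le17mqc$.

Let $\omega^{(j)}$ consist of the first $j$ coordinates of $\omega(\beta^*)$ followed by zeros. Suppose that, for every $t\neq0$, each $g_j$ with $j\ge1$ is correct at $(t\tau+\omega^{(j-1)},\rho)$, and $g_0$ is correct at $(t\tau+\omega^{(m)},\rho)$. Then the maps $\varphi_j$ carry $(t\tau,\rho)$ to $(t\tau+\omega(\beta^*),\rho)$, and (\ref{line}) gives
$$
f'(\tau,\rho)=a_{i^*,\beta^*}+b_{i^*,\beta^*}.
$$
Each of these $(q-1)(m+1)$ points is uniformly distributed when $(\tau,\rho)$ is. So $f'$ takes the required value outside a set $\mathcal B$ of density at most $2\eta q(m+1)=1/4$.

\emph{Reducing the error.} By \cite[Theorem 1.1]{MSS}, every finite set has $r$ permutations whose average, as an operator on functions of mean zero, has norm at most $2\sqrt{r-1}/r$. Fix such permutations $\psi_1,\dots,\psi_r$ of $\Omega_\ell$. Let $f_\ell$ be the value taken by more than half of $f'\circ\psi_1,\dots,f'\circ\psi_r$, or zero if there is none. The function $r^{-1}\sum_i1_{\mathcal B}\circ\psi_i$ has mean at most $1/4$ and variance at most $1/r$. By Chebyshev's inequality it reaches $1/2$ on at most a fraction $16/r=\eta$ of $\Omega_\ell$. Everywhere else $f_\ell$ has the required value.

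To compute $f_\ell$, move $f'\circ\psi_i$ into the $i$th factor of $G=G_0^r$ by rule (b), add these $r$ functions, and take the majority by rule (b). The cost is at most $16r\cdot17mqc\le B^{1/k}c$ by (\ref{param}).
\end{IEEEproof}

\begin{IEEEproof}[Proof of Proposition \ref{compare}]
Apply Lemma \ref{retrieve} to binary strings $x,y$, with $a=x$ and $b=0$. Let $S=\Omega_\ell\times G\times G\times G^G$, let $S_0$ consist of the states with $u=0$, and put $M=|G|$. Set $o=1$ when $u=1$, and $o=-1$ otherwise. Then (P1) is clear, and (P3) holds because $\eta\le1/100$. The bounds on $|S_0|$ follow from $|\Omega_\ell|=q^{m\ell}=L^{1+1/k}$, since $G$ depends only on $k$.

Merge the public steps into neighboring private steps. Insert identity steps so that the parties alternate, the first step is the identity, and the length is even. This gives $T=O(L^{1/k})$. A private step only translates $u$, so a given state has at most $|G|$ possible images and preimages under it. Composition with fixed permutations preserves this property, which proves (P2).
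\end{IEEEproof}

\section{From programs to symmetric matrices}
\label{matrices}

We write $H^+$ for the Moore--Penrose pseudoinverse of $H$, and $H^\top$ for the transpose.

\begin{definition}
Let $\Lambda\ge1$. A family of real symmetric $p\times p$ matrices $H_x$, $x\in\{0,1\}^L$, together with a real $p\times w$ matrix $E$, is \emph{$\Lambda$-admissible} if $\|H_x\|\le\Lambda$, $\|E\|\le\Lambda$, $p\le\Lambda w$, and every difference $H=H_x-H_y$ with $x\ne y$ satisfies
\begin{itemize}
\item[(A1)] $\dim\ker H\le w/12800$;
\item[(A2)] $\|H^+\|\le\Lambda$;
\item[(A3)] $E^\top H^+E$ is diagonal with entries in $[-3,3]$, and after multiplication by a suitable common sign at least $97\%$ of its diagonal entries are at least one.
\end{itemize}
\end{definition}

\begin{proposition}
\label{simulate}
Suppose that a program of length $T$ satisfies (P1)--(P3), and that $w=|S_0|\ge10^6(T+1)L$. Put $K=400(T+1)M$. Then there is a $\Lambda$-admissible family with
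$$
p=2(T+1)KMw,\qquad\Lambda=O(T^{40}),
$$
where the implied constant depends only on $M$.
\end{proposition}

The rest of this section proves the proposition. A codeword does not know whether it will be the first or the second term of a difference. We therefore use colors to make the two messages take turns.

\subsection{The construction}

Let $V=\{0,\dots,T\}\times S\times\{1,\dots,K\}$ be the set of \emph{nodes}. The first coordinate of a node is its \emph{layer}. Put $K'=51200(T+1)KM$. For every message $x$, choose colors $\chi_s(x)\in\{1,\dots,K\}$ for $s\in S$, and tags $\xi_\nu(x)\in\{1,\dots,K'\}$ for $\nu\in V$, such that for all $x\ne y$
\begin{equation}
\label{collisions}
|\{s:\chi_s(x)=\chi_s(y)\}|\le\frac{w}{200(T+1)},\qquad
|\{\nu:\xi_\nu(x)=\xi_\nu(y)\}|\le\frac{w}{25600}.
\end{equation}
Independent uniform choices work with positive probability. Indeed, each count is binomial with mean at least $6L$, and each bound is twice the mean. By Chernoff's inequality a given bound fails with probability at most $e^{-2L}$, and there are fewer than $4^L$ bounds.

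Say that $x$ \emph{owns} the node $\nu=(t,s,c)$ if $c=\chi_s(x)$. Define a matrix $Y_x$ on $\R^V$, with standard basis $(e_\nu)$, as follows. If $x$ does not own $\nu$, then $Y_xe_\nu=0$. If it does, then
\begin{equation}
\label{Y}
Y_xe_\nu=e_\nu-\sum_{c'\ne\chi_{s'}(x)}e_{(t+1,s',c')},\qquad s'=\pi_x^{t+1}(s),
\end{equation}
where the sum is omitted for $t=T$. Let $W_x$ be diagonal, with entry $o(s)$ at the nodes $(T,s,\chi_s(x))$ and zero elsewhere.

The \emph{type} of $x$ at $\nu=(t,s,c)$ is the list
$$
\chi_s(x),\quad s^-=(\pi^t_x)^{-1}(s),\quad\chi_{s^-}(x),\quad s^+=\pi_x^{t+1}(s),\quad\chi_{s^+}(x),\quad\xi_\nu(x),
$$
with undefined items omitted. It determines row $\nu$ and column $\nu$ of both $Y_x$ and $W_x$. By (P2), at most $\Theta=K^3M^2K'$ types occur at a given node. Number them by distinct integers in $\{1,\dots,\Theta\}$. Put
$$
\kappa=\frac1{100(T+1)},\qquad\gamma=\frac{\kappa}{\Theta},
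$$
and let $\Delta_x$ be the diagonal matrix whose entry at $\nu$ is $\gamma$ times the number of the type of $x$ at $\nu$. Finally, set
$$
A_x=Y_x+\Delta_x,\qquad
H_x=\begin{pmatrix}0&A_x\\A_x^\top&W_x\end{pmatrix},\qquad
E=\begin{pmatrix}E_0\\0\end{pmatrix},
$$
where the column of $E_0$ indexed by $s\in S_0$ is $\sum_{c=1}^Ke_{(0,s,c)}$.

The sums in (\ref{Y}) belonging to different nodes have disjoint supports. So the off-diagonal part of $Y_x$ has norm at most $\sqrt K$, and
\begin{equation}
\label{norms}
\|H_x\|\le\sqrt K+3,\qquad\|E\|=\sqrt K,\qquad p=2|V|=2(T+1)KMw .
\end{equation}

\subsection{The kernel and the pseudoinverse of a difference}

Fix $x\ne y$, and write $A=A_x-A_y$, $W=W_x-W_y$ and $H=H_x-H_y$. Call a node \emph{dead} if $x$ and $y$ have the same type there. The row and column of a dead node vanish in both $A$ and $W$. From now on we restrict $A$, $W$ and the rows of $E_0$ to the remaining nodes. We call these \emph{unowned}, \emph{single} or \emph{double}, according as none, one or both of $x,y$ own them. A node with exactly one owner is never dead.

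Write $A=D-N$, where $D$ is diagonal and $N$ maps each layer into the next. All diagonal entries of $D$ have absolute value at least $\gamma$, and at single nodes their absolute values lie in $[1-\kappa,1+\kappa]$. The matrix $J=ND^{-1}$ satisfies $J^{T+1}=0$ and $\|J\|\le2\sqrt K/\gamma$. Thus $A$ is invertible, with
\begin{equation}
\label{series}
A^{-1}=D^{-1}(I+J+\dots+J^T),
\end{equation}
where the last term is the $T$th power of $J$.

Let $Q$ be the coordinate projection onto the single nodes. The columns of $N$ at unowned nodes vanish. Its rows at double nodes also vanish, because the sum in (\ref{Y}) never contains a node owned by $x$, and likewise for $y$. Therefore
\begin{equation}
\label{insert}
J^2=JQJ .
\end{equation}

Consider a single node $\nu=(t,s,\chi_s(x))$ with $t<T$, and let $s'=\pi^{t+1}_x(s)$. Among the nodes in the sum (\ref{Y}), only one owned by $y$ can be single. Hence
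\begin{equation}
\label{move}
QJe_\nu=
\begin{cases}
|D_{\nu\nu}|^{-1}\,e_{(t+1,s',\chi_{s'}(y))}&\text{if }\chi_{s'}(x)\ne\chi_{s'}(y),\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The same formula holds with $x$ and $y$ exchanged. Since the steps of the program are permutations, distinct single nodes have distinct successors. It follows that $\|QJQ\|\le(1-\kappa)^{-1}$.

By (\ref{insert}) we now have $\|J^i\|\le(1-\kappa)^{-T}\|J\|^2\le2\|J\|^2$ for $2\le i\le T$. As $K=O(T)$ and $\gamma^{-1}=O(T^6)$, equation (\ref{series}) gives
$$
\|A^{-1}\|\le8TK\gamma^{-3}=O(T^{20}).
$$
The matrix $H$ vanishes on the two coordinates belonging to each dead node. On the other coordinates it is invertible, with inverse
\begin{equation}
\label{Hinv}
\begin{pmatrix}-(A^{-1})^\top WA^{-1}&(A^{-1})^\top\\A^{-1}&0\end{pmatrix}.
\end{equation}
Dead nodes have equal tags, so (\ref{collisions}) gives (A1). Since $\|W\|\le1$, we obtain (A2) with $\Lambda=O(T^{40})$. Such a $\Lambda$ can also be taken to cover the bounds in (\ref{norms}).

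\subsection{The sign of a difference}

It remains to prove (A3). By (\ref{Hinv}),
$$
-E^\top H^+E=(A^{-1}E_0)^\top W(A^{-1}E_0).
$$
The diagonal matrix $W$ is supported on the single nodes $(T,s,c)$. Its entry there is $o(s)$ if the owner is $x$, and $-o(s)$ if the owner is $y$. We compute the columns of $A^{-1}E_0$ at these nodes.

An unowned node of layer zero has a zero column in $N$. So does a double node of layer zero, because $\pi^1_x=\pi^1_y$ is the identity and the two sums in (\ref{Y}) cancel. Thus only single nodes of layer zero contribute. For such a node, (\ref{insert}) gives $QJ^Te_\nu=(QJQ)^Te_\nu$, with $T$ again an exponent.

By (\ref{move}), the column indexed by $s\in S_0$ is therefore described by at most two paths. The first starts at the node owned by $x$ and follows the run on $(x,y)$, with ownership alternating. As $T$ is even, it ends at the node with state $\Pi_{x,y}(s)$ owned by $x$. The second follows the run on $(y,x)$, and ends at the node with state $\Pi_{y,x}(s)$ owned by $y$. A path is lost exactly when it meets a state at which the colors of $x$ and $y$ agree.

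Up to sign, the coefficient at the end of a surviving path is a product of $T+1$ numbers in $[(1+\kappa)^{-1},(1-\kappa)^{-1}]$. Its square lies in $[0.98,1.03]$. Different paths have different endpoints, so $-E^\top H^+E$ is diagonal, with entries of absolute value at most $2.06$. If both paths from $s$ survive, its entry at $s$ is
$$
\alpha\,o(\Pi_{x,y}(s))-\alpha'\,o(\Pi_{y,x}(s)),\qquad\alpha,\alpha'\in[0.98,1.03].
$$
If in addition both runs give the correct output, this entry is $(\alpha+\alpha')\sgn(x,y)$.

At each of the $T+1$ times, the state of either run is an injective function of $s$. By (\ref{collisions}), at most $w/100$ starting states lose a path. By (P3), at most $2w/100$ give a wrong output in one of the two runs. This proves (A3), and with it Proposition \ref{simulate}. \hfill\IEEEQED

\section{Removing the kernel}
\label{border}

We now attach a random border to each $H_x$. We use the following standard estimate \cite[Theorem II.13]{DS}. If $U$ is an $a\times b$ matrix of independent standard real Gaussians and $t>0$, then each of the inequalities
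\begin{equation}
\label{gauss}
\|U\|\le\sqrt a+\sqrt b+t,\qquad \min_{|z|=1}|Uz|\ge\sqrt a-\sqrt b-t
\end{equation}
fails with probability at most $e^{-t^2/2}$.

\begin{proposition}
\label{repair}
Suppose that there is a $\Lambda$-admissible family with $w\ge160000L$. For every integer $j$ with $w/800\le j\le w/400$ there are real symmetric matrices $X_x$, $x\in\{0,1\}^L$, of size $p+j$ such that
$$
\|X_x\|\le1,\qquad\smin(X_x-X_y)\ge c_0\Lambda^{-13}\quad(x\ne y),
$$
where $c_0>0$ is an absolute constant.
\end{proposition}

\begin{IEEEproof}
Put $\delta=\Lambda^{-3}/48$. Take independent standard Gaussian matrices $U_x$ of size $w\times j$ and $U'_x$ of size $p\times j$, and set
$$
Z_x=\frac{EU_x+\delta U'_x}{\sqrt{2w}},\qquad
X_x=\frac1{5\Lambda}\begin{pmatrix}H_x&Z_x\\Z_x^\top&0\end{pmatrix}.
$$
For a pair $x\ne y$, write $H=H_x-H_y$ and $Z=Z_x-Z_y=(EU+\delta U')/\sqrt w$. Here $U$ and $U'$ are again independent standard Gaussian matrices. We apply (\ref{gauss}) with $t=\sqrt j/4$, noting that $\sqrt j\le\sqrt w/20$, to obtain three groups of estimates.

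First, $\|U_x\|,\|U\|\le2\sqrt w$ and $\|U_x'\|,\|U'\|\le2\sqrt{\Lambda w}$. Consequently $\|Z_x\|,\|Z\|\le4\Lambda$ and $\|X_x\|\le1$.

Second, choose the sign as in (A3), and split the rows of $U$ according to whether the corresponding diagonal entry is at least one. The first part has at least $0.97w$ rows and least singular value at least $0.88\sqrt w$. The second has at most $0.03w$ rows and norm at most $0.28\sqrt w$. Hence
$$
w^{-1}\bigl|z^\top U^\top E^\top H^+EUz\bigr|\ge(0.88^2-3\cdot0.28^2)|z|^2\ge|z|^2/2 .
$$
The terms of $Z^\top H^+Z$ involving $\delta$ have total norm at most $8\delta\Lambda^{5/2}+4\delta^2\Lambda^2\le1/4$. Thus
\begin{equation}
\label{definite}
|z^\top Z^\top H^+Zz|\ge|z|^2/4\qquad\text{for all }z\in\R^j .
\end{equation}

Third, let $f=\dim\ker H$, so that $f\le j/16$. The orthogonal projections of the columns of $Z$ onto $\ker H$ are independent centered Gaussian vectors. Their common covariance matrix $\mathcal S$ is at least $(\delta^2/w)I$. In an orthonormal basis of $\ker H$, the restriction of $Z^\top$ is therefore $U''\mathcal S^{1/2}$, with $U''$ standard Gaussian of size $j\times f$. By (\ref{gauss}) the least singular value of $U''$ is at least $\sqrt j/2$. This gives
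\begin{equation}
\label{injective}
|Z^\top v_0|\ge\frac\delta2\sqrt{\frac jw}\,|v_0|\ge\frac\delta{60}|v_0|\qquad\text{for all }v_0\in\ker H ,
\end{equation}
which is trivially true if $f=0$.

Over all messages and pairs we have used at most $7\cdot4^L$ inequalities of the form (\ref{gauss}). Each fails with probability at most $e^{-j/32}\le e^{-6L}$. We may therefore fix a choice for which all of them hold.

Suppose now that $Hv+Zz=a$ and $Z^\top v=b$, with $|a|,|b|\le1$. Write $v=v_0+H^+(a-Zz)$ with $v_0\in\ker H$. The first equation gives $v_0^\top Zz=v_0^\top a$, and the second becomes
\begin{equation}
\label{schur}
Z^\top v_0+Z^\top H^+a-Z^\top H^+Zz=b .
\end{equation}
Multiplying (\ref{schur}) by $z^\top$ and using (\ref{definite}), we get
$$
|z|^2/4\le|v_0|+5\Lambda^2|z| .
$$
On the other hand, (\ref{schur}) and (\ref{injective}) give
$$
|v_0|\le\frac{60}\delta\bigl(1+4\Lambda^2+16\Lambda^3|z|\bigr)\le46080\,\Lambda^6(1+|z|).
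$$
Together these imply $|z|=O(\Lambda^6)$, and then $|v_0|=O(\Lambda^{12})$ and $|v|=O(\Lambda^{12})$, with absolute constants. So $5\Lambda(X_x-X_y)$ is invertible, and its inverse has norm $O(\Lambda^{12})$.
\end{IEEEproof}

\section{The optimal coding gain and related codes}
\label{gain}

\begin{IEEEproof}[Proof of Theorem \ref{main}]
Fix an integer $k>520/\varepsilon$. Implied constants may depend on $k$. Given a large $n$, let $L$ be the largest power of $B$ with $L^{1+6/k}\le n$. Take the program of Proposition \ref{compare}, and put
$$
w_0=|S_0|,\qquad K=400(T+1)M,\qquad p_0=2(T+1)KMw_0=O(L^{1+3/k}).
$$
Replace the program by
$$
a=\Bigl\lfloor\frac{n}{p_0+w_0/800}\Bigr\rfloor
$$
disjoint copies of itself. This preserves $T$ and (P1)--(P3), and gives $w=aw_0$ starting states.

The number $a$ is at least a constant multiple of $L^{3/k}$, while $(T+1)KM=O(L^{2/k})$. For large $n$ we thus have $a\ge10^6(T+1)KM$. In particular $w\ge10^6(T+1)L$. Proposition \ref{simulate} provides an admissible family with $p=ap_0$ and $\Lambda=O(L^{40/k})$. The integer $j=n-p$ satisfies
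$$
\frac w{800}\le j\le\frac w{800}+2p_0\le\frac w{400}.
$$
Proposition \ref{repair} now gives a code of $2^L$ real symmetric $n\times n$ matrices of norm at most one, with $d(\CC)$ at least a constant multiple of $n^{-520/k}$. Also $L\ge B^{-1}n^{1/(1+6/k)}$. For large $n$ these bounds imply $d(\CC)\ge n^{-\varepsilon}$ and $L\ge n^{1-\varepsilon}$.

Since $P(\CC)\le1$, we obtain $\Gamma_n\ge n^{1-3\varepsilon}/4$, and $\varepsilon$ was arbitrary. The upper bound is Proposition \ref{barrier}.
\end{IEEEproof}

The data rate guaranteed by Theorem \ref{main} is $n^{-\varepsilon}$. Superposition raises it to any constant, at a cost in distance.

\begin{corollary}
\label{fixedrate}
For all $R,\varepsilon>0$ and all sufficiently large $n$, there is an $n\times n$ code of data rate at least $R$, with codewords of norm at most one, such that $d(\CC)\ge\exp(-n^\varepsilon)$.
\end{corollary}

\begin{IEEEproof}
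Take the code of Theorem \ref{main} for $\varepsilon/2$. Put $\theta=n^{-\varepsilon/2}/4$ and $\ell=\lceil Rn^{\varepsilon/2}\rceil$, and form all sums $\frac34\sum_{i=1}^\ell\theta^{i-1}X_i$ of its codewords. They have norm at most one. If two sequences of codewords first differ at index $i$, the difference of their sums has least singular value at least
$$
\tfrac34\,\theta^{i-1}\Bigl(4\theta-\frac{2\theta}{1-\theta}\Bigr)\ge\theta^\ell .
$$
Hence there are at least $2^{Rn}$ distinct sums, and $\theta^\ell\ge\exp(-n^\varepsilon)$ for large $n$.
\end{IEEEproof}

\begin{remark}
At a fixed data rate, Remark \ref{sizes} bounds the distance by $\exp(-\Omega(n/\log n))$ for orthogonal designs, and by $\exp(-\Omega(n))$ for number field and quaternionic multi-block codes. One can also repeat a full-rate $a\times a$ division algebra code along the diagonal. Estimating $\smin$ through the determinant then gives roughly $2^{-Rn/(2a)}a^{-O(a)}$, which is $\exp(-n^{1/2+o(1)})$ for the best $a$.
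\end{remark}

\begin{corollary}
For every $\varepsilon>0$ and all sufficiently large $n$ there are
\begin{enumerate}
\item at least $2^{n^{1-\varepsilon}}$ unitary $n\times n$ matrices whose pairwise differences have all singular values at least $n^{-\varepsilon}$;
\item at least $2^{n^{1-\varepsilon}}$ subspaces of dimension $n$ in $\R^{2n}$ such that all principal angles between any two of them are at least $n^{-\varepsilon}/2$.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
Let $X$ range over the code of Theorem \ref{main}. The Cayley transforms $(I+iX)(I-iX)^{-1}$ are unitary, and the difference of two of them is
$$
2i(I-iX)^{-1}(X-X')(I-iX')^{-1}.
$$
The sines of the principal angles between the graphs of $X$ and $X'$ are the singular values of
$$
(I+X'^2)^{-1/2}(X-X')(I+X^2)^{-1/2}.
$$
In both products the two outer matrices have least singular value at least $1/\sqrt2$.
\end{IEEEproof}

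\section{Conclusions and suggestions for further research}

For linear designs, freedom from collapse limits the worst-channel coding gain to $O(\log n)$. We have shown that finite minimum-delay codes reach $n^{1-o(1)}$, which is the exponent of the sphere packing bound. In this asymptotic sense the two aims of \cite{HLL}, density and insensitivity to the channel, can be met together once the lattice structure is given up.

The result is an existence theorem. The threshold for $n$ in our proof is far beyond any practical number of antennas, and we give no efficient decoder. We also do not know whether the factor $n^{o(1)}$ is necessary. The strongest possible statement would provide $2^{cn}$ matrices of norm at most one with $d(\CC)\ge c$, for an absolute constant $c>0$. Even a distance of $n^{-O(1)}$ at a fixed positive data rate would improve on Corollary \ref{fixedrate}. Finally, it would be of interest to know whether a polynomial gain is possible for a linear dispersion code with a small input alphabet.

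\end{document}
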